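\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Large-time behavior of multi-dimensional planar Lax shocks in hyperbolic--elliptic and hyperbolic--parabolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
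We determine the large-time behavior of small localized perturbations of a planar Lax shock in $d\ge2$ space dimensions, under the uniform Evans condition. The system is either coupled with an elliptic equation, as in radiating gas models, or regularized by a physical viscosity, in which case the shock may have any amplitude. The shock front spreads on the scale $t$ and converges to a self-similar solution of the linearized inviscid problem. The rest of the perturbation leaves the shock as diffusion waves. Both are computed from the initial mass by a frequency-dependent form of Liu's one-dimensional decomposition. In particular, a perturbation with nonzero mass decays in $L^2$ exactly like $t^{-d/4}$, whereas the existing theory gives $t^{-(d-1)/4}$.
\end{abstract}

\section{Introduction}

We consider the system
\begin{equation}\label{sys}
\left\{\begin{aligned}
u_t+\sum_{j=1}^d f_j(u)_{x_j}+L\Div q&=\sum_{j,k=1}^d\big(B_{jk}(u)u_{x_k}\big)_{x_j},\\
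-\nabla\Div q+q+\nabla g(u)&=0,
\end{aligned}\right.
\end{equation}
for $x=(x_1,y)\in\RR\times\RR^{d-1}$, $d\ge2$. Here $u\in\RR^n$, $g(u)\in\RR^m$, $q$ consists of $m$ vector fields, $L$ is a constant $n\times m$ matrix, and all nonlinearities are smooth. For $B_{jk}=0$ and $m=1$ this is the hyperbolic--elliptic system of Nguyen \cite{N}, whose shock profiles were constructed in \cite{LMS} and studied in one dimension in \cite{LMNPZ,NPZ}. For $L=0$ it includes the compressible Navier--Stokes equations.

In one dimension, the fate of a perturbed viscous shock was found by Liu \cite{Liu}; see \cite{Ra,HRZ} for large shocks and physical viscosity. The mass of the perturbation splits into a multiple of the jump, which translates the shock, and outgoing components, which travel away as diffusion waves. In several dimensions the behavior is known for scalar equations \cite{Go,GM,HoZ,LY}. There the mass stays on the front and diffuses along it, so that the perturbation decays like a $(d-1)$-dimensional heat kernel.

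For systems, the multi-dimensional theory has given upper bounds. Under the uniform Evans condition, Zumbrun \cite{Z1,Z2,Z3} proved stability of viscous shocks with the $L^2$ rate $t^{-(d-1)/4}$ of the scalar case; see also \cite{GMWZ,N2}. Nguyen \cite{N} obtained the same rate for hyperbolic--elliptic systems. Recently Huang and Xu \cite{HX} proved stability of weak Navier--Stokes--Fourier shocks in $\RR^3$ with no spectral assumption, at the rate $t^{-1/4}$ for data in $H^3\cap\dot H^{-1}$. For the related problem of boundary layers, Nguyen and Zumbrun \cite{NZ} conjectured that the sharp $L^2$ rate is the $d$-dimensional one. None of these works identifies the leading term of the perturbation or the motion of the front. We do so here, and find that systems behave quite differently from scalar equations.

\subsection{Shock profiles}
Let $(U,Q)(x_1)$ be a stationary solution of \eqref{sys} with $U(\pm\infty)=u_\pm$. We write $[h]=h(u_+)-h(u_-)$, $A_j^\pm=df_j(u_\pm)$ and $A^\pm(\xi)=\sum_j\xi_jA_j^\pm$, where $\xi=(\xi_1,\eta)$ is dual to $(x_1,y)$. Fix an integer $s\ge d+8$.

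\medskip
{\bf (S)} The function $U-u_\pm$ and its derivatives of order at most $s+2$ decay exponentially as $x_1\to\pm\infty$. The matrices $A_1^\pm$ are invertible. If $n_+$ is the number of positive eigenvalues of $A_1^+$ and $n_-$ the number of negative eigenvalues of $A_1^-$, then $n_++n_-=n-1$ (Lax condition).

\subsection{Structural assumptions}
{\bf (A1)} One of the following holds near the profile.
\begin{itemize}
\item[(R)] \emph{Radiative case.} $B_{jk}=0$. There is a smooth symmetric $A_0(u)>0$ such that the $A_0df_j$ are symmetric and $A_0Ldg$ is symmetric and nonnegative. The profile is weak: $u_-$ lies in a fixed compact set of states at which (A2) below holds, and $\|U-u_-\|_{W^{s+2,\infty}}$ is sufficiently small.
\item[(V)] \emph{Viscous case.} $L=0$. With $u=(u^I,u^{II})$, the rows of $B_{jk}$ corresponding to $u^I$ vanish, and smooth coordinates $w=(w^I(u^I),w^{II}(u))$ put the system in the form
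\[
\tilde A_0w_t+\sum\tilde A_jw_{x_j}=\sum(\tilde B_{jk}w_{x_k})_{x_j}+(0,\tilde g)^\top ,
\]
with $\tilde g$ quadratic in $\nabla w$. The matrices $\tilde A_0,\dots,\tilde A_d$ are symmetric, $\tilde A_0>0$ is block diagonal, and $\tilde B_{jk}=\operatorname{diag}(0,\tilde b_{jk})$ with $\re\sum\xi_j\xi_k\tilde b_{jk}\ge c|\xi|^2$. The eigenvalues of $(\tilde A_0^{11})^{-1}\tilde A_1^{11}$ are nonzero, of one sign and of constant multiplicity. We set $A_0=dw^\top\tilde A_0\,dw$.
\end{itemize}
In case (V) there is no restriction on the amplitude, and $u^I$ may be absent. Define the diffusion matrices
\[
D^\pm(\xi)=\sum\xi_j\xi_kB_{jk}(u_\pm)+|\xi|^2L\,dg(u_\pm).
\]

{\bf (A2)} For $\xi\ne0$, no eigenvector of $A^\pm(\xi)$ belongs to $\ker D^\pm(\xi)$.

\subsection{Technical hypothesis at the hyperbolic level}
{\bf (H)} The distinct eigenvalues $\omega_j^\pm(\xi)$ of $A^\pm(\xi)$ have constant multiplicity for $\xi\neq0$.

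\medskip
We denote the eigenprojections by $\Pi_j^\pm(\xi)$. They are orthogonal with respect to $A_0(u_\pm)$. The hypothesis on branch points made in \cite{N,Z1} is not needed.

\subsection{The Evans function condition}
With $K=(1-\Delta)^{-1}$ we have $q=-\nabla Kg(u)$, so the linearized operator is
\[
\cL u=-\sum_j\big(df_j(U)u-(dB_{j1}(U)u)U'\big)_{x_j}+\sum_{j,k}\big(B_{jk}(U)u_{x_k}\big)_{x_j}+L(K-1)\big(dg(U)u\big).
\]
Let $\cL_\eta$ be its Fourier transform in $y$. Put $\zeta=(\lambda,\eta)$, $\rho=|\zeta|$, $\tau=\operatorname{Im}\lambda$, and
\[
H^0_\pm(\zeta)=-(A_1^\pm)^{-1}\big(\lambda+iA^\pm(0,\eta)\big),\qquad b(\zeta)=\lambda[u]+i\sum_{j\ge2}\xi_j[f_j].
\]
For $\re\lambda>0$, let $E^0_+(\zeta)$ be the stable subspace of $H_+^0$ and $E^0_-(\zeta)$ the unstable subspace of $H^0_-$. They extend continuously to $\re\lambda\ge0$, $\zeta\ne0$ (see \cite{Kr}, or Lemma \ref{lem-cont}).

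\medskip
{\bf (D1)} If $\re\lambda\ge0$ and $0\ne w\in H^1(\RR)$ solves $\lambda w=\cL_\eta w$, then $\zeta=0$ and $w\in\CC U'$.

\medskip
{\bf (D2)} For $\re\lambda\ge0$, $\zeta\neq0$ and every $M\in\CC^n$, the system
\begin{equation}\label{liu}
A_1^+a_+-A_1^-a_-+\psi\,b(\zeta)=M,\qquad a_\pm\in E^0_\pm(\zeta),\quad\psi\in\CC,
\end{equation}
has a unique solution, denoted $(\psi^0,a^0_\pm)(\zeta)$.

\medskip
Condition (D2) is Majda's uniform Lopatinski condition \cite{Ma}. Near $\zeta=0$ the Evans function is, to leading order, a transversality coefficient times the Lopatinski determinant; see \cite{ZS} and \cite[Section 2.4]{N}. So (D1)--(D2) is the uniform Evans condition written without the Evans function, and we call it (D). It is a theorem for weak extreme shocks with Laplacian viscosity under a convexity assumption \cite{FS}, and it has been verified numerically for monatomic and diatomic Navier--Stokes shocks of all amplitudes \cite{HLZ}.

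\subsection{Main result}
Given an initial perturbation $u_0$, set
\[
M=\int_{\RR^d}u_0\,dx,\qquad \cE_0=\|u_0\|_{H^s}+\sum_{|\beta|\le s}\big\|(1+|x|)\partial^\beta u_0\big\|_{L^1}.
\]
A hat denotes the Fourier transform in $y$, and $\cF$ the transform in all space variables. For this $M$, we use \eqref{liu} to define the \emph{front profile} $\Psi(y)$ and the \emph{diffusion waves} $\Theta_\pm(x,t)$:
\begin{align}
\hat\Psi(\kappa)&=\frac1{2\pi i}\,\mathrm{p.v.}\!\int_{1-i\infty}^{1+i\infty}e^{\lambda}\psi^0(\lambda,\kappa)\,d\lambda,\label{Psi}\\
\cF\Theta_\pm(\xi,t)&=\pm\sum_je^{-it\omega_j^\pm}\exp\big(-t\,\Pi_j^\pm D^\pm\Pi_j^\pm\big)\,\Pi_j^\pm A_1^\pm\,a^0_\pm(-i\omega_j^\pm,\eta).\label{Theta}
\end{align}
In \eqref{Theta}, $\omega_j^\pm$, $\Pi_j^\pm$ and $D^\pm$ are evaluated at $\xi$.

\begin{theorem}\label{main}
Assume (S), (A1), (A2), (H), (D), and $d\ge2$. If $\cE_0$ is sufficiently small, the solution $(\tilde u,\tilde q)$ of \eqref{sys} with $\tilde u(0)=U+u_0$ is global, and $u=\tilde u-U$ has the following properties.
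\begin{itemize}
\item[(i)] \emph{Decay.} For all $t\ge0$,
\begin{align*}
\|u(t)\|_{H^s}+\|\tilde q(t)-Q\|_{H^{s+1}}&\le C\cE_0(1+t)^{-d/4},\\
\|u(t)\|_{L^\infty}&\le C\cE_0(1+t)^{-d/2}\log^2(2+t).
\end{align*}
\item[(ii)] \emph{Self-similar front.} As $t\to\infty$,
\[
\big\|\hat u(x_1,\eta,t)-\hat\Psi(t\eta)\,U'(x_1)\big\|_{L^\infty(\RR\times\RR^{d-1})}\to0.
\]
In particular $t^{d-1}u(x_1,ty,t)\to\Psi(y)U'(x_1)$ in the sense of distributions.
\item[(iii)] \emph{Diffusion waves.} If $d\ge3$, then $t^{d/4}\|u-\Theta_+-\Theta_-\|_{L^2}\to0$. If $d=2$, then $\Psi\in L^2(\RR)$ and
\[
t^{1/2}\big\|u-\Theta_+-\Theta_--t^{-1}\Psi(y/t)U'(x_1)\big\|_{L^2}\to0 .
\]
\item[(iv)] \emph{Sharpness.} There are constants $c,C>0$, independent of $u_0$, such that
\[
c|M|\le\liminf_{t\to\infty}t^{d/4}\|u(t)\|_{L^2}\le\limsup_{t\to\infty}t^{d/4}\|u(t)\|_{L^2}\le C|M|.
\]
\end{itemize}
\end{theorem}

At $\eta=0$, \eqref{liu} is Liu's decomposition of the mass, and $\hat\Psi(0)$ is the coefficient of $[u]$ in it. For general $\eta$, it is the linearized Rankine--Hugoniot condition with a point source $M\delta(t)\delta(y)$. Thus the large-time motion of the front does not depend on the dissipation at all. The dissipation only sets the Gaussian envelopes in \eqref{Theta}, as it does near a constant state \cite{HoZ0}. For a gas with supersonic inflow from $-\infty$ we have $\Theta_-=0$, while $\Theta_+$ consists of a sound wave together with entropy and vorticity carried downstream. Scalar shocks violate (D2), which accounts for their different behavior.

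As in \cite{N,Z1}, we assume (D) and do not verify it. Unlike those works, we require a first moment of the data. The inviscid radiating Euler equations violate (A2) for $d\ge2$, because vorticity is undamped, and so they fall outside both \cite{N} and our theorem. We have not optimized $s$ or the logarithms.

The splitting into low and high frequencies and the use of a damping estimate follow Zumbrun \cite{Z3}. Two other ingredients give the asymptotics. First, we match far-field solutions across the layer using only conservation of mass and a compactness argument. This yields the resolvent up to a bounded error, without any analysis of the singular point of the radiative eigenvalue equation. Second, the leading terms of the resolvent are semi-algebraic in the frequencies. Their variation along a contour is therefore controlled by their supremum, even at glancing points, and one integration by parts captures the cancellation that is lost by taking absolute values. For rational functions this device appears in the proof of the Kreiss matrix theorem by LeVeque and Trefethen \cite{LT}.

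Section 2 treats the end states and Section 3 the resolvent. Section 4 gives the asymptotics of the linearized flow. Section 5, which is independent of Sections 2--4, contains the damping estimates. Theorem \ref{main} is proved in Section 6.

\section{Resolvent solutions at the end states}

We omit the signs $\pm$ when no confusion can arise, and write $\ip{\cdot,\cdot}$ for Hermitian inner products. Put $G=dg(u_\pm)$ and
\[
B(\xi)=\sum\xi_j\xi_kB_{jk}(u_\pm)=\xi_1^2B_{11}+\xi_1B'(\eta)+B(0,\eta).
\]
The symbol of the limiting operator is
\[
P(\xi)=-iA(\xi)-B(\xi)-\frac{|\xi|^2}{1+|\xi|^2}LG=-iA(\xi)-D(\xi)+O(|\xi|^4).
\]
We use two standard consequences of (A1)--(A2) \cite{SK,Z3}:
\begin{equation}\label{SK}
|e^{tP(\xi)}|\le Ce^{-ct|\xi|^2/(1+|\xi|^2)},\qquad \re\big(\Sigma(\xi)P(\xi)\big)\le-c|\xi|^2\Sigma(\xi).
\end{equation}
The second holds for small $\xi$, with a Hermitian matrix $\Sigma(\xi)=A_0+O(|\xi|)$.

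Choose $c_1\in(0,\frac12)$ so that $|P(\xi)|\le\rho/4$ whenever $|\xi|\le c_1\rho$ and $\rho\le1$. Then choose $\theta_0>0$ so small that $c|\xi|^2/(1+|\xi|^2)\ge2\theta_0\rho^2$ whenever $|\xi|\ge c_1\rho$ and $\rho\le1$. For a small $r>0$, which we decrease finitely many times, let
\[
\Omega=\{\zeta:\ 0<\rho\le r,\ \re\lambda\ge-\theta_0\rho^2\},\qquad\sigma=\re\lambda+2\theta_0\rho^2 .
\]
The set $\Omega$ is connected, and $\theta_0\rho^2\le\sigma\le C\rho$ on it. If $|\xi|\le c_1\rho$, then $|\lambda|\ge\rho/2$ and $|(\lambda-P)^{-1}|\le4/\rho$. Otherwise we take the Laplace transform in \eqref{SK}. In both cases
\begin{equation}\label{Pres}
|(\lambda-P(\xi))^{-1}|\le C/\sigma\qquad(\zeta\in\Omega,\ \xi_1\in\RR).
\end{equation}

\subsection{Slow modes}
Let $p(\mu,\zeta)=\lambda-P(-i\mu,\eta)$. A function is \emph{semi-algebraic} if its graph is described by finitely many real polynomial equations and inequalities. By the Tarski--Seidenberg theorem, any function defined from semi-algebraic ones by a first-order formula is semi-algebraic \cite{vdD}.

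\begin{lemma}\label{lem-H}
For $\alpha>0$ and then $r$ small, there are analytic, semi-algebraic matrices $H_\pm(\zeta)=H^0_\pm(\zeta)+O(\rho^2)$, $|\zeta|\le r$, such that
\begin{equation}\label{fact}
p(\mu,\zeta)=F(\mu,\zeta)\big(\mu-H(\zeta)\big),\qquad|\re\mu|\le\alpha .
\end{equation}
In this strip $F^{-1}$ is analytic and uniformly bounded, $F(\mu,\zeta)=F(\mu,0)+O(\rho)$, and $F(\mu,0)=A_1+O(|\mu|)$. For some $C_1$ and all $\zeta\in\Omega$,
\begin{equation}\label{Hres}
|(i\xi_1-H)^{-1}|\le
\begin{cases}C\sum_j\big(\sigma+|\tau+\omega_j(\xi)|\big)^{-1},&|\xi_1|\le C_1\rho,\\
C/|\xi_1|,&|\xi_1|\ge C_1\rho.\end{cases}
\end{equation}
\end{lemma}
\begin{proof}
Since $A_1$ is invertible, the implicit function theorem gives a unique small solution $H=H^0+O(\rho^2)$ of
\[
\lambda+iA(0,\eta)+B(0,\eta)+(A_1-iB'(\eta))H-B_{11}H^2+LG\big(1-(1+|\eta|^2-H^2)^{-1}\big)=0.
\]
It is semi-algebraic because the equation is rational. Subtracting the equation from $p(\mu,\zeta)$ gives \eqref{fact} with
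\[
F=A_1-iB'(\eta)-B_{11}(\mu+H)-LG(\mu+H)(1+|\eta|^2-\mu^2)^{-1}(1+|\eta|^2-H^2)^{-1}.
\]
The matrix $F(i\xi_1,0)$ is invertible for real $\xi_1$: it equals $A_1$ at $\xi_1=0$, and $i\xi_1F(i\xi_1,0)=-P(\xi_1,0)$ is invertible for $\xi_1\ne0$. Its inverse stays bounded as $|\xi_1|\to\infty$. In case (R) this is because $F\to A_1$. In case (V) it follows by taking a Schur complement in $\tilde A_1-i\xi_1\tilde B_{11}$, since $\tilde A_1^{11}$ and $\tilde b_{11}$ are invertible. A Neumann series extends the bound to small $|\re\mu|+\rho$.

Take $C_1$ with $|H|\le C_1\rho/2$. This gives the second line of \eqref{Hres}. For $|\xi_1|\le C_1\rho$ we have $(i\xi_1-H)^{-1}=(\lambda-P)^{-1}F$ and $\lambda-P=i(\tau+A(\xi))+O(\sigma)$. If $\min_j|\tau+\omega_j|$ exceeds a large multiple of $\sigma$, we use a Neumann series. Otherwise we use \eqref{Pres}.
\end{proof}

Hence $H_\pm$ has no imaginary eigenvalue on $\Omega$. Let $E_+(\zeta)$ be the stable subspace of $H_+$ and $E_-(\zeta)$ the unstable subspace of $H_-$. They are continuous and semi-algebraic on $\Omega$. Taking $\eta=0$ and $\lambda>0$ small shows that $\dim E_\pm=n_\pm$.

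\begin{lemma}\label{lem-en}
For $\zeta\in\Omega$ and $a\in E_\pm(\zeta)$,
\[
\|e^{H_\pm x_1}a\|_{L^2(\RR_\pm)}\le C\sigma^{-1/2}|a|,\qquad\pm\ip{A_0A_1^\pm a,a}\ge-C\rho^{1/4}|a|^2 .
\]
\end{lemma}
\begin{proof}
We treat the sign $+$; the other is symmetric. The Fourier transform of $1_{x_1>0}e^{Hx_1}a$ is $z(\xi_1)=(i\xi_1-H)^{-1}a$. Let $I=[-\Lambda\rho,\Lambda\rho]$, where $C_1\le\Lambda\le\rho^{-1/4}$. On $I$ we have $(\lambda-P)z=Fa=A_1a+O(\Lambda\rho|a|)$, and
\[
\re\ip{\Sigma(\lambda-P)z,z}\ge(\re\lambda+c|\xi|^2)\ip{\Sigma z,z}\ge c'\sigma|z|^2-C|a|^2 .
\]
The last step uses $c|\xi|^2\ge2\theta_0\rho^2$ if $|\xi|\ge c_1\rho$, and $|z|\le C|a|/\rho$ otherwise.

Fourier inversion at the jump gives $\mathrm{p.v.}\int_\RR z=\pi a$. Outside $I$ we have $z=a/(i\xi_1)+O(\rho|a|/\xi_1^2)$, so $\int_Iz=\pi a+O(|a|/\Lambda)$. Integrating over $I$,
\[
c'\sigma\|z\|^2_{L^2(I)}\le\pi\ip{A_0A_1a,a}+C(\Lambda^{-1}+\Lambda\rho)|a|^2+C(\Lambda\rho)^{3/2}|a|\,\|z\|_{L^2(I)} .
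\]
By Young's inequality and $\sigma\ge\theta_0\rho^2$,
\[
\tfrac12c'\sigma\|z\|_{L^2(I)}^2\le\pi\ip{A_0A_1a,a}+C(\Lambda^{-1}+\Lambda^3\rho)|a|^2 .
\]
The choice $\Lambda=\rho^{-1/4}$ proves the second claim. The choice $\Lambda=C_1$ proves the first, since $\|z\|^2_{L^2(\RR\setminus I)}\le C|a|^2/\rho$.
\end{proof}

\subsection{The inviscid limit}
For viscous systems the next lemma is due to M\'etivier and Zumbrun \cite{MZ}. We give a proof covering both cases, in the spirit of the theory of invariant semidefinite subspaces \cite{RR}.

\begin{lemma}\label{lem-cont}
If $\zeta_k\in\Omega$, $\rho_k\to0$ and $\zeta_k/\rho_k\to\zeta^*$, then $E_\pm(\zeta_k)\to E^0_\pm(\zeta^*)$. The limit depends only on $\zeta^*$, and is continuous on $\{|\zeta^*|=1,\ \re\lambda^*\ge0\}$.
\end{lemma}
\begin{proof}
We treat the sign $+$. Let $E$ be a limit point of $E_+(\zeta_k)$. If $\re\lambda^*>0$, then $H^0=H^0(\zeta^*)$ has no imaginary eigenvalue and $E$ is its stable subspace. Suppose $\zeta^*=(i\tau,\eta)$. Then $H^0=iJ$, where $J=-A_1^{-1}(\tau+A(0,\eta))$ is symmetric for the Hermitian form $[a,a']=\ip{A_0A_1a,a'}$. This form has positive index $n_+$.

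The space $E$ has dimension $n_+$, is invariant under $H^0$, and is nonnegative for the form by Lemma \ref{lem-en}. The spectrum of $H^0|_E$ lies in the closed left half-plane. So $E$ is the sum of a subspace of the stable space $E^s$ of $H^0$ and of its intersections with the generalized eigenspaces $\cG$ of real eigenvalues of $J$.

Let $\xi_1^*$ be such an eigenvalue. Then $\xi^*=(\xi_1^*,\eta)\neq0$, and exactly one $j$ satisfies $\tau+\omega_j(\xi^*)=0$. Write $\tau+\omega_j(\xi_1,\eta)\sim c_*(\xi_1-\xi_1^*)^\ell$ with $c_*\ne0$. If $m_j$ is the multiplicity of $\omega_j$, then $\dim\cG=\ell m_j$. Put $Z=J-\xi_1^*$, and let $\Pi_\cG$ be the spectral projection. The identity $(\xi_1-J)^{-1}=(\tau+A(\xi))^{-1}A_1$ shows that the pole at $\xi_1^*$ has order $\ell$, with leading coefficient
\begin{equation}\label{laurent}
Z^{\ell-1}\Pi_\cG=c_*^{-1}\Pi_j(\xi^*)A_1 .
\end{equation}
This has rank $m_j$, so all Jordan blocks of $Z|_\cG$ have size $\ell$. Moreover, for $a\in\cG$,
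\[
[Z^{\ell-1}a,a]=c_*^{-1}\ip{A_0\Pi_jA_1a,\Pi_jA_1a},
\]
which has the sign of $c_*$ whenever $Z^{\ell-1}a\ne0$.

Let $e\in E\cap\cG$ with $Z^{h-1}e\ne0=Z^he$. Then $e=Z^{\ell-h}a$ with $Z^{\ell-1}a\ne0$. Put $\nu=2h-\ell-1$. If $\nu\ge0$, then $[Z^\nu e,e]=[Z^{\ell-1}a,a]\ne0$. If $\nu\ge1$, we also have $[Z^\nu e,Z^\nu e]=0$, which contradicts the Cauchy--Schwarz inequality on $E$. If $\nu=0$, then $c_*>0$. Therefore $E\cap\cG\subset\ker Z^{h_*}$, where $h_*=\lceil\ell/2\rceil$ if $c_*>0$ and $h_*=\lfloor\ell/2\rfloor$ if $c_*<0$.

Thus $E\subset E^0:=E^s\oplus\bigoplus_\cG\ker Z^{h_*}$. The summands are orthogonal for the form, $E^s$ is neutral, and $\ker Z^{h_*}=Z^{\ell-h_*}\cG$ is nonnegative by the computation above. Hence $\dim E^0\le n_+$ and $E=E^0$. Since convergence holds along every sequence, a diagonal argument gives the continuity of $E^0$.
\end{proof}

By (D2), Lemma \ref{lem-cont} and compactness of the half-sphere, we obtain the following.

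\begin{lemma}\label{lem-lop}
For $r$ small and $\zeta\in\Omega$, the system \eqref{liu} with $E_\pm(\zeta)$ in place of $E^0_\pm(\zeta)$ has a unique solution $(\psi,a_\pm)(\zeta)$. It is continuous and semi-algebraic, and $\rho|\psi|+|a_\pm|\le C|M|$. Along any sequence as in Lemma \ref{lem-cont}, $\rho_k\psi(\zeta_k)\to\psi^0(\zeta^*)$ and $a_\pm(\zeta_k)\to a^0_\pm(\zeta^*)$.
\end{lemma}

\section{Resolvent bounds in low-frequency regions}

Write $\partial=\partial_{x_1}$, $\cM(\zeta)=\lambda-\cL_\eta$ and $\cM_\pm(\zeta)=p_\pm(\partial,\zeta)$. We use the norms
\[
\|u\|_{H^k_\alpha}=\|e^{\alpha\sqrt{1+x_1^2}}u\|_{H^k(\RR)},\qquad\|u\|_{\hat H^k}=\|(1+|\eta|+|\partial|)^ku\|_{L^2(\RR)} .
\]
We take $\alpha<1/2$, smaller than half the decay rate in (S), and $r$ so small that $|H_\pm|\le\alpha/2$. Proposition \ref{prop-damp} below provides $c_0>0$ such that
\begin{equation}\label{damp}
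\|u\|_{\hat H^1}\le C\big(\|\cM(\zeta)u\|_{\hat H^1}+\|u\|_{L^2}\big)\qquad\text{for }u\in H^1,\ \re\lambda\ge-c_0 .
\end{equation}

\subsection{Localization}
Let $\chi_+$ be smooth, with $\chi_+=0$ for $x_1\le-1$ and $\chi_+=1$ for $x_1\ge1$, and put $\chi_-=1-\chi_+$. Define
\[
T_\pm=\cM\chi_\pm-\chi_\pm\cM_\pm,\qquad\tilde T_\pm=\cM_\pm\chi_\pm-\chi_\pm\cM .
\]
For bounded $\zeta$ and $k=\pm1$, these operators map $H^{k+2}_{-\alpha}$ boundedly into $H^k_\alpha$, and are Lipschitz in $\zeta$. For the differential terms this follows from (S). For the nonlocal term we use in addition that $K_\eta=(1+|\eta|^2-\partial^2)^{-1}$ is bounded on the weighted spaces, and that $[K_\eta,\chi_\pm]=K_\eta[\partial^2,\chi_\pm]K_\eta$.

The operator $\cM(0)$ is in divergence form, and $\cM_\pm(0)=\partial F_\pm(\partial,0)$. Integration by parts gives, first for compactly supported $z$ and then by density,
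\begin{equation}\label{mass}
\int T_\pm(0)z\,dx_1=\int\chi_\pm'\,F_\pm(\partial,0)z\,dx_1,\qquad z\in H^3_{-\alpha}.
\end{equation}
For a constant $z=a$, the right side is $\pm A_1^\pm a$. The operator $\cM(\zeta)-\cM(0)$ has order at most one and size $O(\rho)$. Also $\cM(0)U'=0$, and a direct integration gives
\begin{equation}\label{massU}
\int\cM(\zeta)U'\,dx_1=b(\zeta)+O(\rho^2).
\end{equation}

\begin{lemma}\label{lem-approx}
Let $\zeta_k\to\zeta$ with $\re\lambda_k\ge-c_0$, and suppose that $p_\pm(i\xi_1,\zeta)^{-1}$ is bounded for $\xi_1\in\RR$. If $\|u_k\|_{H^1}=1$ and $\cM(\zeta_k)u_k\to0$ in $H^1$, then $\cM(\zeta)$ has a nontrivial kernel in $H^1$.
\end{lemma}
\begin{proof}
A weak limit of $u_k$ lies in the kernel. Suppose it is zero. As $\tilde T_\pm:H^1\to H^{-2}$ is compact,
\[
\cM_\pm(\zeta)\chi_\pm u_k=\chi_\pm\cM(\zeta)u_k+\tilde T_\pm u_k\to0\quad\text{in }H^{-2}.
\]
So $u_k\to0$ in $H^{-2}$, then in $L^2$ by interpolation, and then in $H^1$ by \eqref{damp}. This is a contradiction.
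\end{proof}

\subsection{Localized sources}
\begin{proposition}\label{prop-loc}
Let $r$ be small, $\zeta\in\Omega$ and $f\in H^1_\alpha$. Every solution $u\in H^1$ of $\cM(\zeta)u=f$ has the form
\begin{equation}\label{dec}
u=\psi U'+\chi_+e^{H_+x_1}a_++\chi_-e^{H_-x_1}a_-+w,\qquad a_\pm\in E_\pm(\zeta),
\end{equation}
where
\begin{gather}
\rho|\psi|+|a_\pm|+\|w\|_{H^1}+\|w\|_{L^2_\alpha}\le C\|f\|_{H^1_\alpha},\label{loc1}\\
A_1^+a_+-A_1^-a_-+\psi\,b(\zeta)=\int f\,dx_1+O\big(\rho\|f\|_{H^1_\alpha}\big).\label{loc2}
\end{gather}
\end{proposition}
\begin{proof}
\emph{Step 1: decomposition.} By \eqref{fact},
\[
(\partial-H_+)\chi_+u=F_+(\partial,\zeta)^{-1}(\chi_+f+\tilde T_+u).
\]
The right side lies in $H^{-1}_\alpha$, because $F_+^{-1}$ is analytic and bounded in the strip. Since $|H_+|\le\alpha/2$, this equation also has a solution in $e^{-\alpha x_1}L^2$. The two solutions differ by some $e^{H_+x_1}a_+$, and $a_+\in E_+$ because $u\in L^2$. The same argument applies at $-\infty$. This gives \eqref{dec} with $w\in H^1\cap L^2_\alpha$, and we choose $\psi$ so that $w\perp U'$ in $L^2$.

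\emph{Step 2: the remainder.} Put $\mathsf a=\rho|\psi|+|a_+|+|a_-|$ and $\|w\|_*=\|w\|_{H^1}+\|w\|_{L^2_\alpha}$. Since $\cM_\pm e^{H_\pm x_1}a_\pm=0$,
\begin{equation}\label{weq}
\cM(\zeta)w=\tilde f:=f-\psi\,\cM(\zeta)U'-\sum_\pm T_\pm(\zeta)e^{H_\pm x_1}a_\pm,\qquad\|\tilde f\|_{H^1_\alpha}\le\|f\|_{H^1_\alpha}+C\mathsf a .
\end{equation}
On the lines $\re\mu=\mp\alpha$ we have $|p_\pm^{-1}|\le C/(1+|\mu|)$. Apply this to $\cM_\pm\chi_\pm w=\chi_\pm\tilde f+\tilde T_\pm w$ to get $\|w\|_{L^2_\alpha}\le C(\|\tilde f\|_{H^1_\alpha}+\|w\|_{H^1})$. Together with \eqref{damp},
\begin{equation}\label{west}
\|w\|_*\le C\big(\|f\|_{H^1_\alpha}+\mathsf a+\|w\|_{L^2}\big).
\end{equation}

\emph{Step 3: conservation of mass.} Integrate \eqref{weq} over $\RR$. The left side gives $O(\rho\|w\|_*)$. On the right we use \eqref{mass}, \eqref{massU} and $\|e^{Hx_1}a-a\|_{H^3_{-\alpha}}\le C\rho|a|$. The result is
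\begin{equation}\label{RH}
A_1^+a_+-A_1^-a_-+\psi b=\int f\,dx_1+O\big(\rho(\mathsf a+\|w\|_*)\big).
\end{equation}
For small $r$, Lemma \ref{lem-lop} then gives $\mathsf a\le C(\|f\|_{H^1_\alpha}+\rho\|w\|_*)$. Hence \eqref{west} improves to $\|w\|_*\le C(\|f\|_{H^1_\alpha}+\|w\|_{L^2})$.

\emph{Step 4: compactness.} Suppose that $\|w\|_*\le C\|f\|_{H^1_\alpha}$ fails for every choice of $r$ and $C$. Then there are $\zeta_k\to0$ and solutions with $\|w_k\|_*=1$ and $f_k\to0$. By Step 3, $\mathsf a_k\to0$ and $\|w_k\|_{L^2}\ge c$. The embedding $H^1\cap L^2_\alpha\subset L^2$ is compact, so a subsequence converges in $L^2$ to some nonzero $w\in H^1$ with $w\perp U'$. By \eqref{weq}, $\cL_0w=0$. This contradicts (D1). So \eqref{loc1} holds, and \eqref{RH} gives \eqref{loc2}.
\end{proof}

Combining the proposition with Lemmas \ref{lem-en} and \ref{lem-lop}, and using $\sigma^{-1/2}\le C/\rho$, we get
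\begin{equation}\label{loc3}
\|u\|_{H^1}\le C\Big(\rho^{-1}\Big|\int f\,dx_1\Big|+\|f\|_{H^1_\alpha}\Big).
\end{equation}

\subsection{Existence of the resolvent}
From now on $r$ is fixed, and $r_1=r/2$.

\begin{proposition}\label{prop-res}
For some $\theta\in(0,\theta_0]$, the resolvent $R(\zeta)=\cM(\zeta)^{-1}$ exists on $H^1$ in the region
\[
\cO=\big\{\zeta:\ \eta\ne0,\ \re\lambda\ge-\theta\min(\tau^2+|\eta|^2,r_1^2)\big\}.
\]
It is uniformly bounded on $\hat H^1$ for $\zeta\in\cO$ with $\rho\ge r_1$.
\end{proposition}
\begin{proof}
We claim that $\|u\|_{\hat H^1}\le C\|\cM(\zeta)u\|_{\hat H^1}$ for $\rho\ge r_1$ and $\re\lambda\ge-\theta r_1^2$, if $\theta$ is small. Otherwise there are $\zeta_k$ with $\rho_k\ge r_1$ and $\re\lambda_k\ge-1/k$, and $u_k$ with $\|u_k\|_{\hat H^1}=1$ and $\|\cM(\zeta_k)u_k\|_{\hat H^1}\to0$.

If $|\eta_k|\to\infty$, then $\|u_k\|_{L^2}\to0$. If $\eta_k$ is bounded and $|\lambda_k|\to\infty$, then $\lambda_ku_k$ is bounded in $H^{-1}$, and again $\|u_k\|_{L^2}\to0$. Both cases contradict \eqref{damp}. So we may assume $\zeta_k\to\zeta\ne0$ with $\re\lambda\ge0$. Then $p_\pm(i\xi_1,\zeta)^{-1}$ is bounded, by \eqref{SK} away from $\xi=0$ and because $\lambda\neq0$ if $\eta=0$. Lemma \ref{lem-approx} now contradicts (D1). This proves the claim.

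Points of $\cO$ with $\rho\le r$ lie in $\Omega$. There $\cM(\zeta)$ is injective by Proposition \ref{prop-loc}, hence bounded below by Lemma \ref{lem-approx} and \eqref{Pres}. Thus, for fixed $\eta$, the section of $\cO$ contains no approximate eigenvalue, and so no boundary point of the spectrum. It is connected and contains all large real $\lambda$, which belong to the resolvent set. Hence it lies in the resolvent set.
\end{proof}

\subsection{General sources}
Let $X=L^2\cap L^\infty(\RR)$ and $Y=L^1\cap H^3(\RR)$, and put
\[
\gamma(\zeta)=1+\sum_\pm\int_{-1}^1|(i\xi_1-H_\pm)^{-1}|\,d\xi_1 .
\]
With $(\psi,a_\pm)(\zeta)$ from Lemma \ref{lem-lop}, set $v_\pm=1_{\pm x_1>0}\,e^{H_\pm x_1}a_\pm(\zeta)$.

\begin{proposition}\label{prop-gen}
For $\zeta\in\cO$ with $\rho\le r$,
\begin{gather}
\|Rh\|_X\le C\rho^{-1}\gamma\|h\|_Y,\qquad\|R\,\partial N\|_X\le C\gamma\|N\|_Y,\label{gen1}\\
\|R(M\chi_+')-\psi U'-v_+-v_-\|_X\le C|M|,\qquad\|v_\pm\|_{L^\infty}\le C\gamma|M|.\label{gen2}
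\end{gather}
\end{proposition}
\begin{proof}
Let $z_\pm=\cM_\pm^{-1}h=(\partial-H_\pm)^{-1}F_\pm^{-1}h$. Splitting the Fourier integral at $|\xi_1|=1$ and using \eqref{Hres}, we find
\begin{equation}\label{zest}
\|z_\pm\|_{W^{3,\infty}}\le C\gamma\|h\|_Y,\qquad\|z_\pm\|_{H^1}\le C(\gamma/\sigma)^{1/2}\|h\|_Y\le C\rho^{-1}\gamma\|h\|_Y .
\end{equation}
Since $\chi_++\chi_-=1$,
\begin{equation}\label{glue}
Rh=\chi_+z_++\chi_-z_--Rf,\qquad f=T_+z_++T_-z_- .
\end{equation}
Here $\|f\|_{H^1_\alpha}\le C\gamma\|h\|_Y$, so \eqref{loc3} gives the first bound in \eqref{gen1}.

If $h=\partial N$, then $z_\pm=F_\pm(\partial,0)^{-1}N+\tilde z_\pm$, where
\[
\tilde z_\pm=\big(F_\pm(\partial,\zeta)^{-1}-F_\pm(\partial,0)^{-1}\big)N+H_\pm\cM_\pm^{-1}N .
\]
Applying \eqref{zest} to $N$ gives $\|\tilde z_\pm\|_{H^3_{-\alpha}}\le C\rho\gamma\|N\|_Y$ and $\|z_\pm\|_{H^1}\le C\gamma\|N\|_Y$. So $\|f\|_{H^1_\alpha}\le C\gamma\|N\|_Y$. By \eqref{mass},
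\[
\int f\,dx_1=\int(\chi_+'+\chi_-')N\,dx_1+O(\rho\gamma\|N\|_Y)=O(\rho\gamma\|N\|_Y).
\]
Now \eqref{loc3} and \eqref{glue} give the second bound in \eqref{gen1}.

Next apply Proposition \ref{prop-loc} to $f=M\chi_+'$. By \eqref{loc2} and Lemma \ref{lem-lop}, the coefficients in \eqref{dec} differ from $\psi(\zeta)$ by $O(|M|)$ and from $a_\pm(\zeta)$ by $O(\rho|M|)$. By Lemma \ref{lem-en}, these errors contribute $O(|M|)$ in $H^1$. The term $w$ and the replacement of $\chi_\pm$ by sharp cutoffs contribute $O(|M|)$ in $X$. Finally, the Fourier transform of $v_\pm-1_{\pm x_1>0}e^{-|x_1|}a_\pm$ has $L^1$ norm at most $C\gamma|M|$.
\end{proof}

\section{Solution operator estimates}

Let $S(t)=e^{t\cL}$, and fix $t_0\geq2$ large. For $t\ge t_0$ and $\eta\ne0$, define the upward oriented arc
\[
\Gamma=\big\{\lambda=i\tau+t^{-1}-\theta(\tau^2+|\eta|^2):\ \tau^2+|\eta|^2\le r_1^2\big\},
\]
which is empty if $|\eta|>r_1$. On $\Gamma$ we have $\zeta\in\cO$, $\rho\le r$, and
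\begin{equation}\label{onG}
\sigma\ge t^{-1},\qquad\rho\approx|\tau|+|\eta|+t^{-1},\qquad|e^{\lambda t}|\le Ce^{-\theta(\tau^2+|\eta|^2)t}.
\end{equation}
Here $\approx$ means that the ratio of the two sides is bounded above and below.

\subsection{Reduction to the leading term}
\begin{lemma}\label{lem-contour}
For $t\ge t_0$ and $\eta\neq0$,
\begin{gather}
\Big\|e^{t\cL_\eta}h-\frac1{2\pi i}\int_\Gamma e^{\lambda t}R(\zeta)h\,d\lambda\Big\|_{\hat H^1}\le Ce^{-ct}\|h\|_{\hat H^5},\label{HF}\\
\int_\Gamma\gamma\,|e^{\lambda t}|\,|d\lambda|\le Ct^{-1/2}\log t\;e^{-\theta|\eta|^2t/2}.\label{gint}
\end{gather}
\end{lemma}
\begin{proof}
We use the identity
\[
Rh=(\lambda+2)^{-1}h+(\lambda+2)^{-2}(\cL_\eta+2)h+(\lambda+2)^{-2}R(\cL_\eta+2)^2h .
\]
By Proposition \ref{prop-res}, the contour in the inverse Laplace formula can be moved to the union of $\Gamma$ and the part of the line $\re\lambda=t^{-1}-\theta r_1^2$ on which $\tau^2+|\eta|^2\ge r_1^2$. On that part the last two terms are absolutely integrable, and the first is integrated by parts. This gives \eqref{HF}.

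For $\Lambda\ge|\eta|+t^{-1}$ we have $\int_{\Gamma\cap\{|\tau|\le\Lambda\}}\gamma\,d\tau\le C\Lambda\log t$. Indeed, by \eqref{Hres}, the range $|\xi_1|\ge C_1\rho$ contributes at most $C\log t$ to $\gamma$. In the remaining range $|\xi_1|\le C\Lambda$, and we integrate $(t^{-1}+|\tau+\omega_j(\xi)|)^{-1}$ first in $\tau$. Taking $\Lambda=|\eta|+2^kt^{-1/2}$ and summing over $k\ge0$ with the Gaussian weight in \eqref{onG} gives \eqref{gint}.
\end{proof}

For $p\in\{1,2,\infty\}$, set
\[
\tn{v}_p=\big\|\,\|\hat v(\cdot,\eta)\|_X\big\|_{L^p(d\eta)},\qquad\varepsilon_p(t)=(1+t)^{-\frac12-\frac{d-1}{2p}}\log(2+t).
\]
Then $\|v\|_{L^2}\le C\tn v_2$ and $\|v\|_{L^\infty}\le C\tn v_1$. Define $W=\Phi(y,t)U'(x_1)+V_++V_-$ by
\[
\hat\Phi=\frac1{2\pi i}\int_\Gamma e^{\lambda t}\psi(\zeta)\,d\lambda,\qquad\hat V_\pm=\frac1{2\pi i}\int_\Gamma e^{\lambda t}v_\pm\,d\lambda .
\]
Note that $V_\pm$ is supported in $\pm x_1\ge0$.

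\begin{proposition}\label{prop-S}
For $p\in\{1,2,\infty\}$ and $1\le j\le d$,
\begin{align}
\tn{S(t)\partial_{x_j}N}_p&\le C\varepsilon_p(t)\|N\|_{W^{d+7,1}},&&t\ge0,\label{S1}\\
\tn{S(t)u_0-W(t)}_p&\le C\varepsilon_p(t)\,\cE_0,&&t\ge t_0 .\label{S2}
\end{align}
Moreover $\tn{S(t)u_0}_p\le C\cE_0$ for $t\le t_0$.
\end{proposition}
\begin{proof}
For any $h$ we have $(1+|\eta|)^d\|\hat h(\cdot,\eta)\|_{\hat H^5}\le C\|h\|_{W^{d+6,1}}$. This controls the error in \eqref{HF}. With Proposition \ref{prop-damp}(a), it also controls the times $t\le t_0$. By \eqref{gen1} and $|\eta|\le\rho$,
\[
\|R\,\widehat{\partial_{x_j}N}\|_X\le C\gamma\|N\|_{W^{4,1}}\quad\text{on }\Gamma .
\]
So \eqref{S1} follows from \eqref{gint} on taking the $L^p$ norm in $\eta$.

For \eqref{S2}, write $\hat u_0(\cdot,\eta)=M\chi_+'+\partial N+h$, with
\[
N=\int_{-\infty}^{x_1}\big(\hat u_0(\cdot,0)-M\chi_+'\big),\qquad h=\hat u_0(\cdot,\eta)-\hat u_0(\cdot,0).
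\]
The first moment gives $\|N\|_Y\le C\cE_0$ and $\|h\|_Y\le C|\eta|\cE_0$. By Proposition \ref{prop-gen},
\[
\|R\hat u_0-\psi U'-v_+-v_-\|_X\le C\gamma\cE_0,
\]
and we conclude with \eqref{gint}.
\end{proof}

\subsection{Oscillatory integrals}
\begin{lemma}\label{lem-osc}
Let $\Xi(\tau,\varpi)$ be a vector-valued semi-algebraic function of $\tau\in\RR$ and of finitely many real parameters $\varpi$. There is a constant $C$ with the following property. For any $\varpi$, any compact interval $I$ on which $\Xi(\cdot,\varpi)$ is continuous, any $C^1$ path $\lambda(\tau)$ and any $t>0$,
\[
\Big|\int_Ie^{\lambda(\tau)t}\,\Xi(\tau,\varpi)\,d\lambda(\tau)\Big|\le\frac Ct\,\sup_I|e^{\lambda t}|\,\sup_I|\Xi| .
\]
\end{lemma}
\begin{proof}
By the monotonicity and uniform finiteness theorems \cite[Chapter 3]{vdD}, $I$ splits into a number of intervals, bounded independently of $\varpi$, on which every real component of $\Xi$ is monotone. So the total variation of $\Xi$ on $I$ is at most $C\sup_I|\Xi|$. Write $e^{\lambda t}d\lambda=t^{-1}d(e^{\lambda t})$ and integrate by parts.
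\end{proof}

The arc $\Gamma$ depends algebraically on $(\tau,\eta,t)$. The lemma therefore applies on any subarc to rational expressions in $\zeta$, $\xi_1$, $H_\pm$, $\psi$, $a_\pm$ and constant vectors, with a constant independent of $t$ and $\xi$.

\subsection{The front}
\begin{proposition}\label{prop-front}
The integral \eqref{Psi} converges, and
\begin{equation}\label{front}
|\hat\Phi(\eta,t)|\le\frac{C|M|\,e^{-\theta|\eta|^2t}}{1+t|\eta|},\qquad|\hat\Psi(\kappa)|\le\frac{C|M|}{1+|\kappa|}.
\end{equation}
Moreover $\sup_{\eta\ne0}|\hat\Phi(\eta,t)-\hat\Psi(t\eta)|\to0$ as $t\to\infty$.
\end{proposition}
\begin{proof}
On $\Gamma$ we have $|\psi|\le C|M|/(|\tau|+|\eta|+t^{-1})$, so Lemma \ref{lem-osc} gives the first bound. It also shows that the part $|\tau|\ge\Lambda/t$ of $\Gamma$ contributes $O(|M|/\Lambda)$. The function $\psi^0$ is semi-algebraic and homogeneous of degree $-1$. So the same argument shows that \eqref{Psi} converges, that the part $|\tau|\ge\Lambda$ contributes $O(|M|/\Lambda)$, and that the second bound holds.

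By \eqref{front}, it remains to prove convergence uniformly for bounded $\kappa=t\eta$. Substitute $\lambda=\lambda'/t$. The part $|\tau|\le\Lambda/t$ of $\Gamma$ becomes an arc which tends in $C^1$ to the segment $[1-i\Lambda,1+i\Lambda]$. On it, $t^{-1}\psi(\lambda'/t,\kappa/t)-\psi^0(\lambda',\kappa)\to0$ uniformly, by Lemma \ref{lem-lop}. Let $t\to\infty$ and then $\Lambda\to\infty$.
\end{proof}

Integrating \eqref{front} in $\eta$, we obtain for $t\ge t_0$
\begin{equation}\label{Phinorm}
\|\Phi\|_{L^\infty}\le C|M|t^{-d/2}\log t,\qquad
\|\Phi\|_{L^2}\le C|M|\begin{cases}t^{-1/2},&d=2,\\ \varepsilon_2(t),&d\ge3.\end{cases}
\end{equation}
If $d=2$, then $(1+|\kappa|)^{-1}\in L^2(\RR)$. Dominated convergence in the variable $\kappa$ then gives
\begin{equation}\label{Phi2}
t^{1/2}\|\Phi(y,t)-t^{-1}\Psi(y/t)\|_{L^2(\RR)}\to0 .
\end{equation}

\subsection{The diffusion waves}
By (A1)--(A2), $\re\ip{A_0Dz,z}\ge c|\xi|^2|z|^2$ for $z$ in the range of $\Pi_j$. Hence $|\cF\Theta_\pm|\le C|M|e^{-c|\xi|^2t}$. The terms of \eqref{Theta} are $A_0$-orthogonal, and $a^0_\pm$ is homogeneous of degree zero. So by scaling,
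\begin{equation}\label{scale}
\|A_0(u_\pm)^{1/2}\Theta_\pm(t)\|_{L^2}=t^{-d/4}\|A_0(u_\pm)^{1/2}\Theta_\pm(1)\|_{L^2}.
\end{equation}

\begin{proposition}\label{prop-far}
For $t\ge t_0$,
\begin{equation}\label{Vest}
\|V_\pm\|_{L^2}\le C|M|t^{-d/4},\qquad\sup_{x_1}|\hat V_\pm(x_1,\eta,t)|\le C|M|t^{-1/2}\log t\;e^{-\theta|\eta|^2t/2}.
\end{equation}
Moreover $t^{d/4}\|V_\pm-\Theta_\pm\|_{L^2}\to0$ as $t\to\infty$.
\end{proposition}
\begin{proof}
The second bound follows from \eqref{gen2} and \eqref{gint}. For the rest we start from
\begin{equation}\label{FV}
\pm\cF V_\pm(\xi,t)=\frac1{2\pi i}\int_\Gamma e^{\lambda t}(i\xi_1-H)^{-1}a\,d\lambda=\frac1{2\pi i}\int_\Gamma e^{\lambda t}(\lambda-P(\xi))^{-1}F(i\xi_1,\zeta)\,a\,d\lambda,
\end{equation}
where $a=a_\pm(\zeta)$.

\emph{Step 1: a pointwise bound.} We claim that
\begin{equation}\label{ptw}
|\cF V_\pm(\xi,t)|\le C|M|\Big(e^{-c|\xi|^2t}+\frac{e^{-\theta|\eta|^2t}}{1+t|\xi_1|}\Big).
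\end{equation}
By \eqref{Hres} and \eqref{onG}, $|(i\xi_1-H)^{-1}|\le Ct$ on $\Gamma$. Fix a large constant $C_2$. If $|\xi_1|\le C_2(|\eta|+t^{-1})$, Lemma \ref{lem-osc} bounds \eqref{FV} by $C|M|e^{-\theta|\eta|^2t}\le C|M|e^{-c|\xi|^2t}$.

Otherwise we split $\Gamma$ at $|\tau|=|\xi_1|/C_2$. On the outer arcs $|e^{\lambda t}|\le Ce^{-c|\xi|^2t}$, and the lemma gives the first term of \eqref{ptw}. On the inner arc $C_1\rho\le|\xi_1|$, so $|(i\xi_1-H)^{-1}|\le C/|\xi_1|$, and the lemma gives the second term. This proves \eqref{ptw}.

The two terms of \eqref{ptw} have $L^2$ norms $O(t^{-d/4})$ and $O(t^{-(d+1)/4})$. So the first bound in \eqref{Vest} holds. Put $\epsilon=t^{-1/2}$ and $\xi=\epsilon\xi'$. By dominated convergence in $\xi'$, it now suffices to prove that
\begin{equation}\label{goal}
\cF V_\pm(\epsilon\xi',t)-\cF\Theta_\pm(\epsilon\xi',t)\to0\quad\text{for each fixed }\xi'=(\xi_1',\eta')\text{ with }\eta'\ne0 .
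\end{equation}
In the rest of the proof, constants may depend on $\xi'$ and $M$.

\emph{Step 2: localization at the poles.} For small $\delta>0$, let $\Gamma_j$ be the disjoint subarcs of $\Gamma$ on which $|\tau+\omega_j(\xi)|\le\delta\epsilon$. Off these arcs, \eqref{Hres} and $\rho\ge\epsilon|\eta'|$ give $|(i\xi_1-H)^{-1}|\le C/(\delta\epsilon)$. By Lemma \ref{lem-osc}, that part of \eqref{FV} is $O(\epsilon/\delta)$.

On $\Gamma_j$, the point $\zeta/\epsilon$ is within $\delta+O(\epsilon)$ of $\zeta_j=(-i\omega_j(\xi'),\eta')$. By Lemmas \ref{lem-H} and \ref{lem-lop},
\[
\lim_{\delta\to0}\ \limsup_{\epsilon\to0}\ \sup_{\Gamma_j}\big|F(i\xi_1,\zeta)a(\zeta)-A_1a^0(\zeta_j)\big|=0 .
\]
Also $|(\lambda-P)^{-1}|\le Ct$ on $\Gamma$. So Lemma \ref{lem-osc} allows us to replace $Fa$ on $\Gamma_j$ by the constant vector $A_1a^0(\zeta_j)$, with an error that vanishes in the same iterated limit. This step is valid at glancing frequencies too.

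\emph{Step 3: residues.} Close $\Gamma_j$ to the left by two horizontal segments and a vertical segment on $\re\lambda=-\delta\epsilon$. Since $P(\xi)=-iA(\xi)+O(\epsilon^2)$, on these segments $|(\lambda-P)^{-1}|\le C/(\delta\epsilon)$ for small $\epsilon$. There we also have $\int|e^{\lambda t}||d\lambda|\le C/t$, so the segments contribute $O(\epsilon/\delta)$.

The eigenvalues of $P(\xi)$ lie to the left of $\Gamma$, by \eqref{Pres}. The closed contour therefore surrounds exactly the group of eigenvalues within $O(\epsilon^2)$ of $-i\omega_j(\xi)$. If $\tilde\Pi_j$ is the total projection of this group, we obtain
\[
\frac1{2\pi i}\int_{\Gamma_j}e^{\lambda t}(\lambda-P)^{-1}d\lambda=e^{tP}\tilde\Pi_j+O(\epsilon/\delta).
\]
By first-order perturbation theory for the semisimple eigenvalue $\omega_j$, the restriction of $P(\xi)$ to the range of $\tilde\Pi_j$ is conjugate, by a matrix $I+O(\epsilon)$, to $-i\omega_j(\xi)-\Pi_jD(\xi)\Pi_j+O(\epsilon^3)$ on the range of $\Pi_j$. As $t=\epsilon^{-2}$,
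\[
e^{tP}\tilde\Pi_j=e^{-it\omega_j(\xi)}\exp\big(-t\,\Pi_jD(\xi)\Pi_j\big)\Pi_j+O(\epsilon).
\]
Summing over $j$, and letting $\epsilon\to0$ and then $\delta\to0$, gives \eqref{goal}.
\end{proof}

\begin{lemma}\label{lem-nonzero}
There is $c>0$ such that $\|\Theta_+(1)\|_{L^2}+\|\Theta_-(1)\|_{L^2}\ge c|M|$ for all $M\in\RR^n$.
\end{lemma}
\begin{proof}
Since $\Theta_\pm$ is linear in $M$, it suffices to show that $\Theta_+(1)=\Theta_-(1)=0$ forces $M=0$. In that case, by continuity, $\Pi_jA_1a^0_\pm(-i\omega_j(\xi),\eta)=0$ for all $j$ and all $\xi\ne0$.

Take $\zeta=(i,\eta)$ with $\eta$ small. At $\eta=0$, the roots $\xi_1$ of the equations $1+\omega_j(\xi_1,0)=0$ are real and simple, and the corresponding multiplicities $m_j$ add up to $n$. By the implicit function theorem the same holds for small $\eta$. So all eigenvalues of the matrix $J$ of Lemma \ref{lem-cont} are real, with $\ell=1$. By \eqref{laurent}, its spectral projections are multiples of the matrices $\Pi_jA_1$. They add up to the identity, and hence $a^0_\pm(i,\eta)=0$.

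Now \eqref{liu} reads $M=\psi^0(i,\eta)\,b(i,\eta)$ for all small $\eta$. If $M\ne0$, it follows that $[f_j]=k_j[u]$ for some real $k_j$, $j\ge2$. Then $b$ vanishes at $\lambda=-i\sum_{j\ge2}k_j\xi_j$ for every $\eta$, which contradicts (D2).
\end{proof}

\section{Damping estimates}

\begin{proposition}\label{prop-damp}
Assume (S), (A1) and (A2).

(a) The operator $\cL_\eta$, with domain $\{u\in H^1:\cL_\eta u\in H^1\}$, generates a $C^0$ semigroup whose norm on $\hat H^1$ is at most $Ce^{Ct}$, uniformly in $\eta$. The estimate \eqref{damp} holds for some $c_0>0$.

(b) The Cauchy problem for $u=\tilde u-U$ is locally well posed in $H^s$. As long as $\|u\|_{H^s}$ remains small, the solution can be continued and satisfies
\begin{equation}\label{nldamp}
\|u(t)\|_{H^s}^2\le Ce^{-ct}\|u_0\|_{H^s}^2+C\int_0^te^{-c(t-t')}\|u(t')\|_{L^2}^2\,dt' .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Case (V).} The semigroup bound, part (b), and the uniform $\hat H^1$ resolvent bound for large $\rho$ and $\re\lambda\ge-c_0$ are results of Zumbrun \cite{Z2}, \cite[Sections 3--4]{Z3}. The resolvent bound gives \eqref{damp} for large $\rho$. For bounded $\zeta$, the equation $\cM(\zeta)u=f$ is a nondegenerate ordinary differential equation, of first order in $w^I$ and of second order in $w^{II}$. So $\|u\|_{H^1}\le C(\|f\|_{L^2}+\|u\|_{L^2})$ by interpolation.

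\emph{Case (R).} For $m=1$ the damping estimate is in \cite[Section 5]{N}. We recall the argument, which does not depend on $m$. Local existence and generation are standard, since the equation is a symmetrizable hyperbolic system perturbed by a term of order zero. By \cite{SK}, there is a Hermitian matrix $\cK(\xi)$, homogeneous of degree one, such that at $u_-$
\[
\re\big(|\xi|^2A_0L\,dg+i\cK(\xi)A(\xi)\big)\ge c|\xi|^2 .
\]
Let $v_t+\sum df_j(\tilde u)v_{x_j}+L\,dg(\tilde u)v=h$, with $\|\tilde u-u_-\|_{W^{1,\infty}}+\|\tilde u_t\|_{L^\infty}\le C\delta$. For $C_0$ large,
\[
\mathsf E(v)=\sum_j\ip{A_0(\tilde u)v_{x_j},v_{x_j}}+\ip{\cK(-i\nabla)v,v}+C_0\|v\|_{L^2}^2
\]
is equivalent to $\|v\|_{H^1}^2$. Differentiate in time, integrate by parts, and freeze the remaining coefficients at $u_-$. The inequality for $\cK$ gives
\[
\frac d{dt}\mathsf E\le-2c\|\nabla v\|_{L^2}^2+C\delta\|v\|^2_{H^1}+C\|v\|_{H^1}\big(\|v\|_{L^2}+\|h\|_{H^1}\big).
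\]
For small $\delta$, therefore,
\begin{equation}\label{kaw}
\frac d{dt}\mathsf E\le-c'\mathsf E+C\|v\|_{L^2}^2+C\|h\|_{H^1}^2 .
\end{equation}
Friedrichs mollifiers justify this for $v\in H^1$.

For (a), take $\tilde u=U$ and transform in $y$. The terms $df_1(U)'v$ and $LK(dg(U)v)$ go into $h$, and have $\hat H^1$ norm at most $C\delta\|v\|_{\hat H^1}+C\|v\|_{L^2}$. Then \eqref{kaw} gives the semigroup bound. Applied to $v=e^{\lambda t}u$, it gives \eqref{damp} with $c_0=c'/8$.

For (b), let $\delta=\|U-u_-\|_{W^{s+2,\infty}}+\|u\|_{H^s}$. The perturbation satisfies
\[
u_t+\sum df_j(\tilde u)u_{x_j}+L\big(g(\tilde u)-g(U)\big)=-\big(df_1(\tilde u)-df_1(U)\big)U'+LK\big(g(\tilde u)-g(U)\big).
\]
Apply \eqref{kaw} to $v=\partial^\beta u$ for $|\beta|\le s-1$. Moser's inequalities give $\|h\|_{H^1}\le C\delta\|u\|_{H^s}+C\|u\|_{H^{s-1}}$. Sum over $\beta$, interpolate $H^{s-1}$ between $L^2$ and $H^s$, and use Gronwall's inequality.
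\end{proof}

\section{Nonlinear analysis}

The perturbation solves $u_t-\cL u=\sum_j\partial_{x_j}N_j$. Each $N_j$ is a sum of local terms of size $O(|u|^2+|u||\nabla u|)$ and of the term
\[
L\,\partial_{x_j}K\big(g(U+u)-g(U)-dg(U)u\big).
\]
The kernel of $\nabla K$ is integrable and $s\ge d+8$. So, as long as $\|u\|_{H^s}$ is small,
\begin{equation}\label{Nest}
\|N_j\|_{W^{d+7,1}}\le C\|u\|_{H^s}^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Define
\[
\mathsf Z(t)=\sup_{0\le t'\le t}(1+t')^{d/4}\|u(t')\|_{L^2}.
\]
As long as $\|u\|_{H^s}$ is small, \eqref{nldamp} gives
\begin{equation}\label{Hs}
\|u(t)\|_{H^s}\le C(\cE_0+\mathsf Z(t))(1+t)^{-d/4}.
\end{equation}
By Duhamel's formula, \eqref{S1} and \eqref{Nest},
\begin{equation}\label{duh}
\begin{aligned}
\tn{u(t)-S(t)u_0}_p&\le C(\cE_0+\mathsf Z(t))^2\int_0^t\varepsilon_p(t-t')(1+t')^{-d/2}\,dt'\\
&\le C(\cE_0+\mathsf Z(t))^2\,\varepsilon_p(t)\log(2+t).
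\end{aligned}
\end{equation}
The last step follows by splitting the integral at $t/2$, because $d/2\ge1$ and the exponent $\frac12+\frac{d-1}{2p}$ is at most $d/2$.

Proposition \ref{prop-S}, \eqref{Phinorm} and \eqref{Vest} give $\|S(t)u_0\|_{L^2}\le C\cE_0(1+t)^{-d/4}$. Also $\varepsilon_2(t)\log(2+t)=o(t^{-d/4})$. Hence
\[
\mathsf Z(t)\le C\cE_0+C(\cE_0+\mathsf Z(t))^2 .
\]
For small $\cE_0$, a continuity argument together with \eqref{Hs} shows that the solution is global and that $\mathsf Z\le C\cE_0$. By \eqref{S2} and \eqref{duh},
\begin{equation}\label{final}
\tn{u(t)-W(t)}_p\le C\cE_0\,t^{-\frac12-\frac{d-1}{2p}}\log^2t,\qquad t\ge t_0,\quad p\in\{1,2,\infty\}.
\end{equation}

\emph{Proof of (i).} The $H^s$ bound is \eqref{Hs}. The bound for $\tilde q$ follows from $\tilde q-Q=-\nabla K(g(\tilde u)-g(U))$. The $L^\infty$ bound follows from \eqref{final} with $p=1$, \eqref{Phinorm}, and the second estimate in \eqref{Vest} integrated in $\eta$.

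\emph{Proof of (ii).} By \eqref{final} with $p=\infty$ and \eqref{Vest}, we have $\hat u-\hat\Phi U'\to0$ in $L^\infty(\RR\times\RR^{d-1})$. Now apply Proposition \ref{prop-front}. The Fourier transform in $y$ of $t^{d-1}u(x_1,ty,t)$ is $\hat u(x_1,\kappa/t,t)$, which gives the convergence in distributions.

\emph{Proof of (iii).} Combine \eqref{final} for $p=2$ with Proposition \ref{prop-far}, and with \eqref{Phinorm} if $d\ge3$ or \eqref{Phi2} if $d=2$.

\emph{Proof of (iv).} The upper bound follows from \eqref{final}, \eqref{Phinorm} and \eqref{Vest}. For the lower bound, fix $\Lambda>0$. By \eqref{Vest} and \eqref{Phinorm},
\[
\|V_\pm\|_{L^2(|x_1|\le\Lambda)}=o(t^{-d/4}),\qquad\|\Phi U'\|_{L^2(|x_1|\ge\Lambda)}\le Ce^{-c\Lambda}|M|t^{-d/4}.
\]
We estimate $u$ from below on $|x_1|\ge\Lambda$. The functions $V_+$ and $V_-$ are supported on opposite sides of the shock, so \eqref{final}, Proposition \ref{prop-far} and \eqref{scale} give
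\[
\liminf_{t\to\infty}t^{d/4}\|u(t)\|_{L^2}\ge c\big(\|\Theta_+(1)\|_{L^2}+\|\Theta_-(1)\|_{L^2}\big)-Ce^{-c\Lambda}|M| .
\]
Letting $\Lambda\to\infty$ and using Lemma \ref{lem-nonzero} completes the proof.
\end{proof}

\end{document}
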